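\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{mathpazo}
\usepackage[left=2.6cm,right=2.6cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Cons}[Def]{Construction}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\numberwithin{equation}{section}

\newcommand{\IR}{\mathbb R}\newcommand{\IC}{\mathbb C}\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}\newcommand{\IT}{\mathbb T}
\newcommand{\A}{\mathcal A}\newcommand{\cH}{\mathcal H}\newcommand{\cS}{\mathcal S}
\newcommand{\Ga}{\Gamma}\newcommand{\ox}{\otimes}\newcommand{\eps}{\varepsilon}
\newcommand{\MR}{\widetilde{P_{d,n}}}
\DeclareMathOperator{\supp}{supp}
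\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Cl}{Cliff}

\begin{document}

\title{Barycenters in Hilbert-Hadamard spaces and the\\ equivariant coarse Novikov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The equivariant coarse Novikov conjecture predicts that a $K$-homology class with zero higher index already vanishes in some Rips complex. Guo, Wang, Wu and Yu proved its rational analytic form for spaces that embed equivariantly and coarsely into an admissible Hilbert-Hadamard space. We give a short proof of their theorem, in two parts.

In the first part, we use barycenters to turn the standard Bott element of $\ell^2(X)$ into an almost flat one. This shows that the equivariant coarse assembly map of a bounded geometry space $X$ is injective whenever $X$ coarsely embeds into a Hilbert-Hadamard space. The injectivity is integral, the group may have torsion, and neither admissibility nor equivariance of the embedding is needed. In the second part, we deduce the rational analytic conjecture from the fact that finite groups are rationally acyclic.
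\end{abstract}

\tableofcontents

\section{Introduction}

Higher index theory reduces the Novikov conjecture, and many questions about positive scalar curvature, to the injectivity of an assembly map. Some geometric hypothesis is needed here: counterexamples to rational injectivity have recently been announced for both the coarse assembly map \cite{OA1} and the Baum-Connes assembly map \cite{OA2}. Two classical hypotheses are nonpositive curvature \cite{Kas88,KS91,KS03,SW07} and coarse embeddability into Hilbert space \cite{Yu00,STY02}.

Hilbert-Hadamard spaces combine the two. They were introduced by S.~Gong, J.~Wu and G.~Yu \cite{GWY}, who proved the Novikov conjecture for groups acting metrically properly by isometries on an \emph{admissible} one, that is, one which is densely exhausted by convex finite-dimensional Hadamard manifolds; see also \cite{GWXY}. L.~Guo, Q.~Wang, J.~Wu and G.~Yu \cite{GWWY} extended this to actions that need not be cobounded. More recently, C.~Tong and X.~Wang \cite{TW26} obtained a rational, non-equivariant version for admissible $\ell^p$-Busemann spaces. G.~Tian and G.~Yu \cite{TY26} treated groups that coarsely embed into the principal examples of \cite{GWY}, by passing to Banach spaces.

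We first recall the maps involved. Let $X$ be a metric space with bounded geometry, and let a countable discrete group $\Ga$ act on it properly by isometries. We call $X$ a \emph{proper $\Ga$-space}. The higher indices on the Rips complexes $P_d(X)$ form the \emph{equivariant coarse assembly map}
\[
\mu_X^\Ga:\lim_{d\to\infty}K_*^\Ga(P_d(X))\to K_*(C^*(X)^\Ga),
\]
whose target is the $K$-theory of the equivariant Roe algebra. Suppose that the action has \emph{equivariant bounded geometry}, which means that the stabilizers have uniformly bounded order. Then $X$ may be replaced by a free $\Ga$-space with bounded geometry, whose Milnor-Rips complexes $\MR(X)$ are free $\Ga$-spaces over $P_d(X)$ (see Section~\ref{sec:MR}). The \emph{Mi\v{s}\v{c}enko-Kasparov assembly map} is the composition
\[
\nu_X^\Ga:\lim_{d,n\to\infty}K_*^\Ga(\MR(X))\xrightarrow{\ \pi_*\ }\lim_{d\to\infty}K_*^\Ga(P_d(X))\xrightarrow{\ \mu_X^\Ga\ }K_*(C^*(X)^\Ga).
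\]
The \emph{rational analytic equivariant coarse Novikov conjecture} asserts that $\nu_X^\Ga$ is rationally injective.

Our purpose is to give a short proof of the main theorem of \cite{GWWY}.

\begin{Thm}[Guo-Wang-Wu-Yu]\label{thm:main}
Let $X$ be a proper $\Ga$-space with equivariant bounded geometry. If $X$ admits a $\Ga$-equivariant coarse embedding into an admissible Hilbert-Hadamard space, then $\nu_X^\Ga\ox\operatorname{id}_\IQ$ is injective.
\end{Thm}

Most of the argument goes into the following statement, which has weaker hypotheses and, to our knowledge, is new.

\begin{Thm}\label{thm:strong}
Let $X$ be a proper $\Ga$-space with bounded geometry. If $X$ admits a coarse embedding, not necessarily equivariant, into a Hilbert-Hadamard space, not necessarily admissible, then $\mu_X^\Ga$ is injective.
\end{Thm}

For embeddings into Hilbert space, compare \cite{STY02,Guo26}. The case $X=\Ga$ of Theorem~\ref{thm:strong} addresses the question about non-equivariant embeddings raised in the introduction of \cite{GWWY}.

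\begin{Cor}\label{cor:groups}
If a countable group $\Ga$ coarsely embeds into a Hilbert-Hadamard space, then its Baum-Connes assembly map is injective. In particular, $\Ga$ satisfies the Novikov conjecture.
\end{Cor}

Let us explain the proof. The approach of \cite{GWWY} uses a $C^*$-algebra attached to the Hilbert-Hadamard space $M$. Its $K$-theory is not known, and getting around this takes twisted Roe and localization algebras, a cutting-and-pasting theorem for them, a deformation of the action on $L^2([0,1],M)$, two K\"unneth formulas, and a substitute for $KK$-theory with real coefficients. We need none of these. We place the Bott element on $\ell^2(X)$, where periodicity is known, and use $M$ only to choose the inner product in which it is measured.

A point $m$ of a Rips complex is a probability measure on $X$. The logarithm at its barycenter in $M$ gives a Euclidean seminorm on the span of $X$. After rescaling $M$, nearby points of $X$ are very close in this seminorm, while only a bounded set of points is close to $m$. Measured in these seminorms, the vector field $u-p$ on $\ell^2(X)$ hardly depends on $p\in P_d(X)$. A correction term independent of $p$ then confines the associated Bott element to a thin neighborhood $U$ of a larger Rips complex. The resulting field is
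\[
\xi(p,u)=A(u-p)+\lambda A^{-1}(u-\bar u),
\]
where $A$ is a positive operator and $\bar u$ is a nearest point projection, both depending only on $u$. It yields a commuting square
\begin{equation}\label{eq:square}
\begin{tikzcd}
K_*^\Ga(P_d(X))\arrow[r,"\iota_*"]\arrow[d,"\Theta_w^*(\,\cdot\,\ox1)"'] & K_*^\Ga(P_e(X))\arrow[d,"\,\cdot\,\ox\beta","\cong"']\\
KK_*^\Ga(C_0(P_e(X))\ox\cS,\A_U)\arrow[r] & KK_*^\Ga(C_0(P_e(X))\ox\cS,\A)
\end{tikzcd}
\end{equation}
for some $e\ge d$. Here $\beta:\cS\to\A$ is the Bott homomorphism of $\ell^2(X)$, and $\A_U$ is the ideal of $\A$ supported in $U$. A given class of index zero is killed by the left map once the field is flat enough, so it is killed by $\iota_*$.

Several ideas come from earlier work. Pairing with almost flat or Lipschitz classes goes back to \cite{GL80,CGM93}; for coarse Bott elements see \cite{Yu00,SW07,GLW26}. The logarithm is used as a Clifford symbol in \cite{Kas88,GWY}. The algebra $\A$ is that of Higson, Kasparov and Trout \cite{HKT98}, written as an algebra of functions as in \cite{GWY}. Building the dual Dirac element on a simplicial model, and not on the curved space itself, is in the spirit of Kasparov and Skandalis \cite{KS91,KS03}. Lemma~\ref{lem:bary} is the known vanishing of the Izeki-Nayatani invariant \cite{IN05} for these spaces. Averaging over probability measures to gain equivariance appears in \cite{Hig00,STY02,KY12}. The cobounded case of Proposition~\ref{pro:pi} is in \cite[Section~7]{BCH94}. What is new is the field $\xi$ and its use in \eqref{eq:square}. We use no result of \cite{GWY} or \cite{GWWY}, and no previously known case of the conjecture.

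The paper is organized as follows. Part~I consists of Sections~\ref{sec:HH}--\ref{sec:flat}. Section~\ref{sec:HH} constructs the seminorms. Sections~\ref{sec:ECN} and~\ref{sec:Bott} treat the left and right maps in \eqref{eq:square}. Section~\ref{sec:flat} constructs $\xi$ and proves Theorem~\ref{thm:strong}. In Part~II, Section~\ref{sec:MR} shows that $\pi_*$ is rationally injective, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}.

\section{Hilbert-Hadamard spaces and their barycenters}\label{sec:HH}

In this section, we extract from a coarse embedding a family of seminorms. They are all that we shall use of the Hilbert-Hadamard space.

As usual, we replace $X$ by an invariant net. Thus $X$ is discrete and $\sup_x\#B(x,R)<\infty$ for every $R$. Let $\IR[X]$ be the real vector space with basis $X$, and let $\ell^2(X)$ be its Hilbert space completion. The Rips complex $P_d=P_d(X)\subseteq\IR[X]$ consists of the probability measures $p=\sum p_xx$ with $\diam(\supp p)\le d$. It is a locally finite, finite-dimensional simplicial complex on which $\Ga$ acts properly. We say that $p$ and $q$ are \emph{$r$-close} if $\diam(\supp p\cup\supp q)\le r$. A \emph{cutoff function} on $P_d$ is a continuous function $c\ge0$ such that $\sum_\gamma c(\gamma p)^2=1$ for all $p$, and whose support meets each $\Ga$-compact set in a compact set. One exists by properness.

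A map $f:X\to M$ is a \emph{coarse embedding} if there are nondecreasing functions $\rho_\pm:[0,\infty)\to[0,\infty)$, with $\rho_-(t)\to\infty$, such that
\[
\rho_-(d_X(x,y))\le d_M(f(x),f(y))\le\rho_+(d_X(x,y)).
\]

\begin{Def}[\cite{GWY}]
A complete CAT(0) space $M$ is a \emph{Hilbert-Hadamard space} if each of its tangent cones embeds isometrically into a real Hilbert space.
\end{Def}

For $b\in M$, fix such an embedding of $T_bM$ that sends the tip to $0$. The logarithm $\log_b$ is then a map from $M$ to a Hilbert space, and
\[
\|\log_by\|=d_M(b,y),\qquad\langle\log_by,\log_bz\rangle=d_M(b,y)\,d_M(b,z)\cos\angle_b(y,z).
\]
It is $1$-Lipschitz by the CAT(0) condition.

\begin{Lem}\label{lem:bary}
Let $y_1,\dots,y_n\in M$, and let $t_1,\dots,t_n\ge0$ have sum $1$. There is $b\in M$ such that $\sum t_i\log_by_i=0$.
\end{Lem}

\begin{proof}
The function $\sum t_i\,d_M(\cdot,y_i)^2$ attains its minimum at a point $b$, the barycenter \cite[Proposition~4.3]{Sturm}. Put $v=\sum t_i\log_by_i$. By the first variation formula \cite[Corollary~II.3.6]{BH}, the initial derivative of this function along the geodesic $[0,1]\to M$ from $b$ to $y_j$ is $-2\langle v,\log_by_j\rangle$. Hence $\langle v,\log_by_j\rangle\le0$. Multiplying by $t_j$ and summing gives $\|v\|^2\le0$.
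\end{proof}

\begin{Pro}\label{pro:seminorms}
Let $f:X\to M$ be a coarse embedding into a Hilbert-Hadamard space, and let $D\ge0$. There are positive semidefinite inner products $\langle\cdot,\cdot\rangle_m$ on $\IR[X]$, for $m\in P_D$, whose seminorms satisfy
\begin{equation}\label{eq:seminorms}
|m|_m=0,\qquad|x-y|_m\le\rho_+(d_X(x,y)),\qquad|x|_m+|y|_m\ge\rho_-(d_X(x,y))-2
\end{equation}
for all $x,y\in X$. Moreover, $m\mapsto|v|_m$ is continuous and $|\gamma v|_{\gamma m}=|v|_m$, for all $v\in\IR[X]$ and $\gamma\in\Ga$.
\end{Pro}

\begin{proof}
Fix $m_0\in P_D$. By Lemma~\ref{lem:bary}, there is $b\in M$ such that the linear map $L$ on $\IR[X]$ given by $Lx=\log_bf(x)$ satisfies $Lm_0=0$. On the open neighborhood $\{m\in P_D:\|Lm\|<1\}$ of $m_0$, put
\[
|v|_m=\Big\|\sum_xv_x(Lx-Lm)\Big\|.
\]
The first two conditions in \eqref{eq:seminorms} are immediate. The third holds because
\[
|x|_m+|y|_m\ge d_M(b,f(x))+d_M(b,f(y))-2.
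\]

All three conditions are preserved by convex combinations of inner products; for the third, use the concavity of the square root. A partition of unity therefore gives a continuous family on all of $P_D$. To make it invariant, replace $|v|_m^2$ by the convex combination $\sum_\gamma c(\gamma m)^2|\gamma v|_{\gamma m}^2$, where $c$ is a cutoff function.
\end{proof}

For probability measures $p,q$ we have $p-q=\sum p_xq_y(x-y)$. It follows that
\begin{equation}\label{eq:close}
|p-q|_m\le\rho_+(r)\quad\text{whenever $p$ and $q$ are $r$-close.}
\end{equation}

\section{The equivariant coarse Novikov conjecture}\label{sec:ECN}

In this section, we recall the index map and show that a class of index zero pairs trivially with every sufficiently flat family of unitaries.

We write $K_*^\Ga(Y)=KK_*^\Ga(C_0(Y),\IC)$. Choose a Borel partition $P_d=\bigsqcup_{x\in X}Z_x$ such that $x\in\supp p$ for all $p\in Z_x$. If $H$ is a Hilbert space with a nondegenerate covariant representation of $C_0(P_d)$, let $\chi_x$ be the projection given by $Z_x$. An operator $T$ on $H$ has \emph{propagation at most $r$} if $\chi_xT\chi_y=0$ whenever $d_X(x,y)>r$.

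Let $D^*$ be the norm closure of the invariant, finite propagation operators that commute with $C_0(P_d)$ modulo compact operators. The locally compact ones among them span a dense subspace of an ideal $C^*$. When $H$ is admissible in the sense of \cite{KY12}, this ideal is the equivariant Roe algebra of $P_d$, and its $K$-theory is canonically $K_*(C^*(X)^\Ga)$. A unitary or a projection over $D^*/C^*$ defines a Kasparov cycle, and this gives a homomorphism
\[
K_{*+1}(D^*/C^*)\to K_*^\Ga(P_d).
\]
Every $z\in K_*^\Ga(P_d)$ can be represented on an admissible module by an invariant operator of finite propagation. So $z$ is the image of a class $\tilde z\in K_{*+1}(D^*/C^*)$, and by definition $\Ind(z)=\partial\tilde z\in K_*(C^*)$; see \cite{HR00,Roe02}. The map $\mu_X^\Ga$ is the limit of these index maps.

\begin{Lem}\label{lem:symmetry}
If $\Ind(z)=0$, then $z$ is represented by a cycle $(H,F)$ in which $F$ is an invariant self-adjoint unitary and a norm limit of finite propagation operators.
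\end{Lem}

\begin{proof}
By exactness, $\tilde z$ lifts to $K_{*+1}(D^*)$. In the even case, the lift is the class of a unitary $V$ over $D^*$, and we take $F=\left(\begin{smallmatrix}0&V^*\\V&0\end{smallmatrix}\right)$. In the odd case, it is $[Q]-[1_k]$ for a projection $Q$ over $D^*$. Since $1_k$ gives a degenerate cycle, we take $F=2Q-1$.
\end{proof}

Let $\IT$ be the unit circle and put $\cS=C_0(\IT\setminus\{1\})$.

\begin{Def}
Let $B$ be a separable $\Ga$-$C^*$-algebra on which $C_0(P_e)$ acts equivariantly by central multipliers. A \emph{controlled family} on $P_d$ is a norm-continuous equivariant family $(w_p)_{p\in P_d}$ of unitaries in $1+B$, such that $p\mapsto a(w_p-1)$ has compact support for each $a\in C_c(P_e)$. It is \emph{$(r,\delta)$-flat} if $\|w_p-w_q\|\le\delta$ whenever $p$ and $q$ are $r$-close. A controlled family defines an equivariant $*$-homomorphism
\[
\Theta_w:C_0(P_e)\ox\cS\to C_0(P_d)\ox B,\qquad\Theta_w(a\ox h)(p)=a\,h(w_p).
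\]
\end{Def}

\begin{Pro}\label{pro:vanishing}
Let $z\in K_*^\Ga(P_d)$ have index zero. There are $r\ge d$ and $\delta>0$ such that, for all $e$ and $B$ and every $(r,\delta)$-flat controlled family $w$,
\[
\Theta_w^*(z\ox1_B)=0\quad\text{in }KK_*^\Ga(C_0(P_e)\ox\cS,B).
\]
\end{Pro}

\begin{proof}
Take $(H,F)$ as in Lemma~\ref{lem:symmetry}. Choose $r\ge d$ and an operator $T$ of propagation at most $r$ with $\|F-T\|\le1/4$. Put $N=\sup_x\#B(x,r)$ and $\delta=1/(4N+4)$.

We keep the names $F$ and $T$ for the induced operators on the Hilbert module $H\ox B$. The family $w$ is a multiplier of $C_0(P_d)\ox B$, so it acts on $H\ox B$ as an invariant unitary $W$. The class $\Theta_w^*(z\ox1_B)$ is given by $F$ and the representation $a\ox h\mapsto a\,h(W)$.

Let $W'=\sum_x\chi_x\ox w_x$. Flatness gives $\|W-W'\|\le\delta$. The commutator $[T,W']$ has matrix entries $\chi_xT\chi_y\ox(w_y-w_x)$. These have norm at most $2\delta$, and at most $N$ of them are nonzero in each row and column. Hence
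\[
\|[F,W]\|\le2\|F-T\|+2\|W-W'\|+\|[T,W']\|\le\tfrac12+2\delta+2N\delta=1.
\]
So $W+s(FWF-W)$ is invertible for $0\le s\le1/2$. Let $W_s$ be the unitary in its polar decomposition. This is a norm-continuous path of invariant unitaries, even in the graded case. It starts at $W$, and $W_{1/2}$ commutes with $F$.

The algebra $C_0(P_e)$ commutes with all adjointable operators on $H\ox B$. Thus the operators whose product with every $a\in C_0(P_e)$ is compact form a closed ideal $J$. We have $[F,W]\in J$, because $a(w-1)\in C_0(P_d)\ox B$. Therefore $W_s-W\in J$, and $[F,h(W_s)]\in J$ for all $h\in\cS$. So the representations $a\ox h\mapsto a\,h(W_s)$, together with $F$, form a homotopy of Kasparov cycles. At $s=1/2$ the cycle is degenerate.
\end{proof}

\section{The Bott homomorphism}\label{sec:Bott}

In this section, we recall the Bott homomorphism of $\ell^2(X)$ and show that the right map in \eqref{eq:square} is an isomorphism. The space $M$ plays no role here.

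Let $\cH=\ell^2(X)\oplus\IR$, with $\Ga$ acting trivially on $\IR$. Its complex Clifford $C^*$-algebra $\Cl(\cH)$ contains each $v\in\cH$ as a self-adjoint element with $v^2=\|v\|^2$. Define the unitary
\[
\omega(v)=-\exp\Big(\frac{\pi i\,v}{\max(1,\|v\|)}\Big)\in\Cl(\cH).
\]
Then $\omega(v)=1$ for $\|v\|\ge1$. The map $\omega$ is $\pi$-Lipschitz, since the projection onto the unit ball is $1$-Lipschitz.

Give the half-space $\Sigma=\ell^2(X)\times[0,\infty)\subseteq\cH$ the weakest topology for which the coordinates $u\mapsto u_x$, $x\in X$, and the norm $u\mapsto\|u\|$ are continuous. These functions identify $\Sigma$ with the closed subset $\{(v,s):\|v\|\le s\}$ of $\IR^X\times[0,\infty)$. Hence $\Sigma$ is locally compact and second countable, and its closed bounded subsets are compact. The function $\|u-p\|$ is continuous on $P_d\times\Sigma$ for every $d$.

\begin{Def}
Let $\A$ be the $C^*$-algebra of bounded functions $\Sigma\to\Cl(\cH)$ generated by
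\[
u\mapsto\varphi(u),\qquad u\mapsto\varphi(u)u,\qquad u\mapsto\varphi(u)x\qquad(\varphi\in C_c(\Sigma),\ x\in X).
\]
It is a separable $\Ga$-$C^*$-algebra, which we regard as ungraded. The \emph{Bott homomorphism} is the equivariant map $\beta:\cS\to\A$ given by $\beta(h)(u)=h(\omega(u))$.
\end{Def}

We shall use equivariant Bott periodicity in the following finite-dimensional form.

\begin{Thm}[\cite{HKT98}; see also {\cite[Theorem~1.1]{Trout}}]\label{thm:HKT}
Let a finite group $\Lambda$ act orthogonally on a finite-dimensional Euclidean space $V$. Grade $C_0(\IR)$ by even and odd functions, and let $t$ and $v$ denote the identity functions of $\IR$ and $V$. Then
\[
C_0(\IR)\to C_0(\IR)\,\widehat\ox\,C_0(V,\Cl(V)),\qquad h\mapsto h(t\,\widehat\ox\,1+1\,\widehat\ox\,v),
\]
induces an isomorphism on the $\Lambda$-equivariant $K$-theory of the underlying ungraded algebras.
\end{Thm}

\begin{Pro}\label{pro:Bott}
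For every $e$, the map $K_*^\Ga(P_e)\to KK_*^\Ga(C_0(P_e)\ox\cS,\A)$, $z\mapsto z\ox[\beta]$, is an isomorphism.
\end{Pro}

\begin{proof}
Let $\Lambda\le\Ga$ be finite and let $I\subseteq X$ be finite and $\Lambda$-invariant. Put $V=\IR[I]$ and write $u=v+v'$ with $v\in V$ and $v'\perp V$. Sending $h\,\widehat\ox\,k$ to the function $u\mapsto h(v')k(v)$ embeds $C_0(\IR)\,\widehat\ox\,C_0(V,\Cl(V))$ in $\A$. The image $\A_I$ is generated by those generators of $\A$ for which $x\in I$ and $\varphi$ depends only on $v$ and $\|v'\|$. The algebras $\A_I$ increase with $I$, and their union is dense by the Stone-Weierstrass theorem. The map $\beta:\cS\to\A_I$ is the map of Theorem~\ref{thm:HKT}, preceded by the homotopy equivalence $\cS\cong C_0(-1,1)\subseteq C_0(\IR)$. By continuity of $K$-theory, $\beta_*:K_*^\Lambda(\cS)\to K_*^\Lambda(\A)$ is an isomorphism.

Since $z\mapsto z\ox1_\cS$ is an isomorphism, it remains to show that
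\[
\beta_*:KK_*^\Ga(C_0(Y)\ox\cS,\cS)\to KK_*^\Ga(C_0(Y)\ox\cS,\A)
\]
is an isomorphism for $Y=P_e$. Filter $P_e$ by the finitely many skeleta of its barycentric subdivision. Each skeleton is an equivariant neighborhood retract of the next, so the corresponding extensions have equivariant completely positive contractive sections and give six-term exact sequences \cite{BS89}. By the five lemma, we may assume that $Y=\bigsqcup_j\Ga/\Lambda_j\times\IR^k$ with each $\Lambda_j$ finite. Countable additivity \cite[Theorem~2.9]{Kas88} and the compression isomorphism \cite{CE01} then give
\[
KK_*^\Ga(C_0(Y)\ox\cS,B)\cong\prod_jK^{\Lambda_j}_{*+k+1}(B),
\]
naturally in $B$. The first paragraph finishes the proof.
\end{proof}

We shall also apply $\omega$ to vector fields other than $u\mapsto u$.

\begin{Def}\label{def:field}
Let $Y$ be a locally compact Hausdorff space and let $O\subseteq Y\times\Sigma$ be open. A map $\xi:O\to\cH$ is a \emph{Bott field over $Y$} if
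\begin{itemize}
\item[(1)] locally on $O$, we have $\xi(y,u)=a(y,u)u+\sum_{x\in I}a_x(y,u)x$, where $I\subseteq X$ is finite and $a$ and the $a_x$ are continuous real functions;
\item[(2)] the set $\{(y,u)\in O:y\in Q,\ \|\xi(y,u)\|\le1\}$ is compact for each compact $Q\subseteq Y$.
\end{itemize}
We extend $\omega(\xi)$ by $1$ outside $O$. Note that (1) makes $\|\xi\|$ continuous.
\end{Def}

\begin{Lem}\label{lem:field}
Let $\xi$ be a Bott field, $\varphi\in C(O)$ and $h\in\cS$. Then $\varphi\cdot h(\omega(\xi))$, extended by zero, defines a norm-continuous map $Y\to\A$. In particular, $\omega(\xi)$ is a norm-continuous family of unitaries in $1+\A$.
\end{Lem}

\begin{proof}
The claim is local in $Y$. By (2) and a partition of unity, we may assume that $\varphi$ has compact support in an open set on which (1) holds. There $\xi$ is bounded, so $h(\omega(\xi))$ is a uniform limit of polynomials in $\xi$. Each $\varphi\xi^k$ is a finite sum of products of a function in $C_c(Y\times\Sigma)$ with a word in $u$ and the elements of $I$. Such a product lies in $C_0(Y)\ox\A$.
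\end{proof}

\section{An almost flat Bott field and proof of Theorem \ref{thm:strong}}\label{sec:flat}

In this section, we construct the square \eqref{eq:square}. Let $f:X\to M$ be a coarse embedding into a Hilbert-Hadamard space. Fix $r\ge d\ge0$ and $0<\eps<1/2$. Rescaling the metric of $M$, we may assume that $\rho_+(r)\le\eps$. Choose $D\ge r$ with $\rho_-(D)>10$, and take the seminorms $|\cdot|_m$, $m\in P_D$, of Proposition~\ref{pro:seminorms}.

\begin{Cons}\label{cons}
We define three auxiliary objects, and then the field. All of them are equivariant.

\emph{The convex sets $\Delta_m$.} By \eqref{eq:seminorms}, the set $\{x:|x|_m\le4\}$ has diameter at most $D$. So the probability measures $q$ on $X$ satisfying
\begin{equation}\label{eq:caps}
q_x\le(4-|x|_m)_+\quad\text{for all }x\in X
\end{equation}
form a compact convex subset $\Delta_m\subseteq P_D$, possibly empty. Here $t_+=\max(t,0)$.

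\emph{The operators $A_m$.} Let $\kappa:[0,\infty)\to[0,1]$ be continuous, compactly supported, and equal to $1$ on $[0,4+\rho_+(D)]$. Put $I_m=\{x:\kappa(|x|_m)\ne0\}$. By \eqref{eq:seminorms}, there is $e\ge D$ such that $\diam I_m\le e$ for all $m$. For $x\in\supp m$ we have $|x|_m=|x-m|_m\le\rho_+(D)$, so $\kappa(|x|_m)=1$. In particular $\supp m\subseteq I_m$, and so $I_m$ stays in a fixed finite set as $m$ varies locally.

Let $G_m\ge0$ be the operator on $\cH$ that has matrix $\kappa(|x|_m)\kappa(|y|_m)\langle x,y\rangle_m$ on $\IR[I_m]$ and vanishes on the orthogonal complement. Put
\[
A_m=(\eps^2+G_m)^{1/2}.
\]
These operators are norm-continuous in $m$. The matrices have uniformly bounded size and entries, so $\eps\le A_m\le C$ for a constant $C$. Moreover,
\begin{equation}\label{eq:A}
\|A_mv\|^2=\eps^2\|v\|^2+|v|_m^2\quad\text{if }\supp v\subseteq\supp m\cup\{x:|x|_m\le4\}.
\end{equation}

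\emph{The neighborhood $U$.} For $\eta>0$, consider the open set $U=\{u\in\Sigma:\dist(u,P_D)<\eta\}$, and put
\[
m(u)=\frac{\sum_x(u_x-\eta)_+\,x}{\sum_x(u_x-\eta)_+}.
\]
If $q\in P_D$ and $\|u-q\|<\eta$, then $q_x-2\eta\le(u_x-\eta)_+\le q_x$ for all $x$. The supports of the points of $P_D$ have bounded size. Hence we can fix $\eta$ so small that $m:U\to P_D$ is well defined and continuous, and
\begin{equation}\label{eq:m}
\|m(u)-u\|\le\frac1{2C},\qquad\supp m(u)\subseteq\supp q\quad\text{for all such $u$ and $q$.}
\end{equation}

\emph{The field.} From now on, $m$ stands for $m(u)$. Consider the open set
\[
O=\{(p,u)\in P_d\times U:|p|_m<2\}.
\]
If $(p,u)\in O$, then $|x|_m<3$ for every $x\in\supp p$, by \eqref{eq:close}. Therefore
\begin{equation}\label{eq:onO}
p\in\Delta_m,\qquad\text{and $p$ and $m$ are $e$-close.}
\end{equation}
Let $\bar u$ be the point of $\Delta_m$ nearest to $u$ in the norm of $\cH$. With $\lambda=2C/\eta$, define
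\[
\xi(p,u)=A_m(u-p)+\lambda A_m^{-1}(u-\bar u),\qquad w_p(u)=\omega(\xi(p,u)).
\]
\end{Cons}

The reason for the factor $A_m^{-1}$ is that it makes the inner product of the two terms of $\xi$ equal to $\lambda\langle u-p,u-\bar u\rangle$. This number is nonnegative, since $p$ lies in the convex set $\Delta_m$. Hence
\begin{equation}\label{eq:key}
\|\xi(p,u)\|^2\ge\|A_m(u-p)\|^2+\lambda^2\|A_m^{-1}(u-\bar u)\|^2.
\end{equation}

Let $\A_U$ be the ideal of $\A$ generated by $C_0(U)$. A function $a\in C_0(P_e)$ acts on it as the central multiplier $u\mapsto a(m(u))$.

\begin{Lem}\label{lem:flat}
The map $\xi$ is a Bott field over $P_d$, and $w$ is an $(r,6\eps)$-flat controlled family in $1+\A_U$.
\end{Lem}

\begin{proof}
Near a point $(p_0,u_0)\in O$, all the sets $I_m$ lie in one finite set $I$. The sets $\Delta_m\subseteq\IR[I]$ vary continuously there in the Hausdorff metric. Indeed, when the bounds \eqref{eq:caps} change slightly, the excess mass can be moved to a fixed point of $\supp p_0$, where the bound stays above $1$. So $\bar u$, which is the point of $\Delta_m$ nearest to $u|_I$, is continuous. It follows that $\xi-(\eps+\lambda/\eps)u$ is locally a continuous map into $\IR[I]$. This is condition (1) of Definition~\ref{def:field}.

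Suppose that $\|\xi(p,u)\|\le1$. Using $|m|_m=0$ and then \eqref{eq:A}, \eqref{eq:m} and \eqref{eq:key}, we get
\begin{equation}\label{eq:inside}
|p|_m=|m-p|_m\le\|A_m(m-p)\|\le\|A_m(u-p)\|+\tfrac12\le\tfrac32,\qquad\|u-\bar u\|\le\frac C\lambda=\frac\eta2.
\end{equation}
The points $p$ and $\bar u$ of $\Delta_m$ are $D$-close. So as $p$ ranges over a compact set $Q$, the point $\bar u$ stays in a finite subcomplex $Q'$ of $P_D$. The set $Q''=\{u\in\Sigma:\dist(u,Q')\le\eta/2\}$ is compact and contained in $U$. By \eqref{eq:inside}, the set in condition (2) is a closed subset of
\[
\{(p,u)\in Q\times Q'':|p|_m\le3/2\},
\]
which is a compact subset of $O$. Thus $\xi$ is a Bott field. By Lemma~\ref{lem:field}, $w$ is a continuous family in $1+\A$. It lies in $1+\A_U$ because $w_p-1$ vanishes outside $Q''$ for $p\in Q$, and it is controlled by \eqref{eq:onO}.

Finally, let $p,q\in P_d$ be $r$-close and let $u\in\Sigma$. Unless $w_p(u)=w_q(u)=1$, we may assume that $(p,u)\in O$ and $\|\xi(p,u)\|\le1$. Then $|q|_m\le3/2+\eps<2$ by \eqref{eq:close} and \eqref{eq:inside}, so $(q,u)\in O$ as well. The second term of $\xi$ does not depend on $p$. Hence \eqref{eq:A} and \eqref{eq:close} give
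\[
\|\xi(p,u)-\xi(q,u)\|^2=\|A_m(p-q)\|^2=\eps^2\|p-q\|^2+|p-q|_m^2\le3\eps^2.
\]
Therefore $\|w_p(u)-w_q(u)\|\le\pi\sqrt3\,\eps\le6\eps$.
\end{proof}

Let $\iota:P_d\to P_e$ be the inclusion. The next lemma shows that \eqref{eq:square} commutes.

\begin{Lem}\label{lem:homotopy}
As $*$-homomorphisms $C_0(P_e)\ox\cS\to C_0(P_d)\ox\A$, the maps $\Theta_w$ and $\iota^*\ox\beta$ are equivariantly homotopic.
\end{Lem}

\begin{proof}
By \eqref{eq:onO}, the segment from $m$ to $p$ lies in $P_e$ and consists of points that are $e$-close to $p$. So by Lemma~\ref{lem:field}, the formula
\[
a\ox h\mapsto\Big((p,u)\mapsto a\big((1-s)m+sp\big)\,h(w_p(u))\Big),\qquad0\le s\le1,
\]
is an equivariant homotopy from $\Theta_w$ to the map $a\ox h\mapsto\iota^*(a)\,h(\omega(\xi))$. By the same lemma, it now suffices to deform $\xi$ to the field $(p,u)\mapsto u$ by equivariant Bott fields over $[0,1]\times P_d$. We do this in three steps.

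First, multiply $\xi$ by a scalar that increases from $1$ to $R=2/(\eps\eta)$. This only shrinks the set in condition (2).

Second, put $A_{m,s}=(\eps^2+sG_m)^{1/2}$ and
\[
\xi_s(p,u)=R\big(A_{m,s}(u-p)+s\lambda A_{m,s}^{-1}(u-\bar u)\big)\quad\text{on }O,\qquad0\le s\le1.
\]
As in \eqref{eq:key}, we have $\|\xi_s\|\ge(2/\eta)\|u-p\|$. The set $\{(p,u):\|u-p\|\le\eta/2\}$ is compact over compact subsets of $P_d$. It is contained in $O$, since on it $\supp m\subseteq\supp p$ by \eqref{eq:m}, and so $|p|_m=|p-m|_m\le\eps$. Thus $(\xi_s)$ is a Bott field, joining $\xi_1=R\xi$ to $\xi_0=(2/\eta)(u-p)$. The same inclusion shows that $\omega(\xi_0)$ does not change when we extend $\xi_0$ by this formula to all of $P_d\times\Sigma$.

Third, join $(2/\eta)(u-p)$ to $u$ linearly on $P_d\times\Sigma$. Condition (2) holds because closed bounded subsets of $\Sigma$ are compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
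Let $z\in K_*^\Ga(P_d)$ have index zero. Take $r$ and $\delta$ from Proposition~\ref{pro:vanishing}, and carry out Construction~\ref{cons} with $\eps<\min(1/2,\delta/6)$. By Lemma~\ref{lem:flat} and Proposition~\ref{pro:vanishing}, we have $\Theta_w^*(z\ox1_{\A_U})=0$. By Lemma~\ref{lem:homotopy}, the inclusion $\A_U\subseteq\A$ maps this class to
\[
(\iota^*\ox\beta)^*(z\ox1_\A)=\iota_*(z)\ox[\beta].
\]
Proposition~\ref{pro:Bott} now gives $\iota_*(z)=0$ in $K_*^\Ga(P_e)$.
\end{proof}

\section{The Milnor-Rips complexes}\label{sec:MR}

We now turn to Part~II and show that $\pi_*$ is rationally injective. In this section $\Ga$ acts freely on $X$, and no embedding is needed.

\begin{Def}[\cite{Yu95,GWWY}]
The \emph{Milnor-Rips complex} $\MR=\MR(X)$ is the space of weighted words $(t_0x_0,\dots,t_kx_k)$ with $k\le n$, $t_i\ge0$, $\sum t_i=1$ and $\diam\{x_0,\dots,x_k\}\le d$. Letters may be repeated, and entries of weight zero may be deleted. The map $\pi:\MR\to P_d$ sends such a word to $\sum t_ix_i$.
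\end{Def}

This is a locally finite complex on which $\Ga$ acts freely and properly, and $\pi$ is proper and equivariant. For a simplex of $P_d$ with vertex set $\sigma$, let $E_{\sigma,n}\subseteq\MR$ be the fiber of $\pi$ over its center. It consists of the words in which each letter of $\sigma$ has total weight $1/\#\sigma$. It is a finite complex, with one cell, a product of simplices, for each word of length at most $n+1$ that uses exactly the letters of $\sigma$.

\begin{Lem}\label{lem:fiber}
Let $\Lambda\le\Ga$ preserve $\sigma$. Then $\lim_nK_*(E_{\sigma,n}/\Lambda)\to K_*(\mathrm{pt})$ is a rational isomorphism.
\end{Lem}

\begin{proof}
Fix a word $y\in E_\sigma=\bigcup_nE_{\sigma,n}$. The concatenations $v\mapsto(sy,(1-s)v)$, $0\le s\le1$, contract $E_\sigma$ to $y$. The group $\Lambda$ acts freely on $\sigma$, so it is finite and permutes the cells freely. Hence $E_\sigma/\Lambda$ is a classifying space for $\Lambda$ and has the rational homology of a point. Now apply the Chern character.
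\end{proof}

The $K$-homology of an infinite disjoint union is a direct product, and products do not commute with direct limits or with $\ox\,\IQ$. Bounded geometry removes this difficulty in the next proof.

\begin{Pro}\label{pro:pi}
For each $d$, the map $\pi_*:\lim_nK_*^\Ga(\MR)\to K_*^\Ga(P_d)$ is rationally injective.
\end{Pro}

\begin{proof}
We first pass to orbit spaces. Let $Y$ be $P_d$ or $\MR$, and let $c$ be a cutoff function on $P_d$ or its pullback to $\MR$. Multiplication by the projection $\sum_\gamma c\,\gamma(c)\,[\gamma]$ defines a $*$-homomorphism $C_0(Y/\Ga)\to C_0(Y)\rtimes\Ga$. Since $K_*^\Ga(Y)\cong KK_*(C_0(Y)\rtimes\Ga,\IC)$ \cite[20.2.7]{Bla}, we obtain maps $K_*^\Ga(Y)\to K_*(Y/\Ga)$. They are compatible with $\pi$ and with the inclusions in $n$. For $Y=\MR$ the action is free, so the $*$-homomorphism is an isomorphism onto a full corner \cite{Green}, and $K_*^\Ga(Y)\cong K_*(Y/\Ga)$. It therefore suffices to show that
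\begin{equation}\label{eq:quotient}
\lim_nK_*(\MR/\Ga)\to K_*(P_d/\Ga)
\end{equation}
is a rational isomorphism.

Filter $P_d$ by the finitely many skeleta of its barycentric subdivision, and filter $\MR$ by their preimages. Direct limits and $\ox\,\IQ$ are exact, so by the five lemma we may treat one stratum at a time. Let $\tau_j\cong\IR^k$ represent the orbits of open $k$-simplices of the subdivision. The stabilizer $\Lambda_j$ of $\tau_j$ fixes it pointwise, and all points of $\tau_j$ have the same support $\sigma_j$. Rescaling the weights of each letter gives a $\Lambda_j$-equivariant homeomorphism $\pi^{-1}(\tau_j)\cong\tau_j\times E_{\sigma_j,n}$. So the map between the strata of the orbit spaces is the projection
\[
\bigsqcup_j\IR^k\times(E_{\sigma_j,n}/\Lambda_j)\to\bigsqcup_j\IR^k.
\]

The sets $\sigma_j$ have bounded size, and $\Lambda_j$ acts freely on $\sigma_j$. Thus the pairs $(\Lambda_j,\sigma_j)$ fall into finitely many isomorphism types, and we may assume that there is only one, say $(\Lambda,\sigma)$. Let $J$ be the index set. The group $K_*(E_{\sigma,n}/\Lambda)$ is finitely generated, so the map on $K$-homology is
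\[
\prod_JK_{*-k}(E_{\sigma,n}/\Lambda)=\IZ^J\ox K_{*-k}(E_{\sigma,n}/\Lambda)\to\IZ^J\ox K_{*-k}(\mathrm{pt}).
\]
By Lemma~\ref{lem:fiber}, it becomes a rational isomorphism in the limit over $n$. Hence so does \eqref{eq:quotient}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to put the two parts together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By definition, $\nu_X^\Ga$ is formed from a free proper $\Ga$-space $X'$ with bounded geometry and an equivariant coarse equivalence $X'\to X$. For example, let $X_0\subseteq X$ contain one point of each orbit, and take $X'=\Ga\times X_0$ with the map $(\gamma,x)\mapsto\gamma x$, distinct points being at distance $1+d_X(\gamma x,\gamma'x')$. This space has bounded geometry because the stabilizers have bounded order.

Any such $X'$ coarsely embeds into the same Hilbert-Hadamard space as $X$. So $\mu_{X'}^\Ga$ is injective by Theorem~\ref{thm:strong}. The map $\pi_*$ for $X'$ is rationally injective, by Proposition~\ref{pro:pi} and passage to the limit over $d$. Under the isomorphism $K_*(C^*(X')^\Ga)\cong K_*(C^*(X)^\Ga)$, we have $\nu_X^\Ga=\mu_{X'}^\Ga\circ\pi_*$. Hence $\nu_X^\Ga$ is rationally injective.
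\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
Take $X=\Ga$ with a proper left-invariant metric. Then $\mu_X^\Ga$ is the Baum-Connes assembly map \cite{Roe02,WY20}, and Theorem~\ref{thm:strong} applies. Its injectivity implies the Novikov conjecture \cite[Section~7]{BCH94}.
\end{proof}

\end{document}
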